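\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\kb}{\kappa_{\mathrm{box}}}
\newcommand{\ko}{\kappa_{\mathrm{osc}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\spn}{\operatorname{span}}

\begin{document}

\title{Nearest Neighbor Distances on a Circle: Generic Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of distinct spacings between the energy levels of a quantum harmonic oscillator with generic frequencies and, more generally, between the points $m\cdot\omega \bmod 1$, where $m$ runs over the integer points of a dilated convex region $tR\subset\RR^d$. For almost every $\omega$ this number was known to be unbounded. We show that its maximum up to time $t$ is at most $(\log t)^{1/2+o(1)}$ in every dimension. It equals $(\log t)^{1/\kappa+o(1)}$ with $\kappa=2$ for every planar region, with $\kappa=4-2/\lceil d/2\rceil$ for boxes of every dimension $d\ge2$, and with $\kappa=3+1/\lfloor d/2\rfloor$ for the oscillator when $d\ge 11$. For the oscillator levels between $E$ and $2E$ we find the exponent for every $d\ge2$. The proofs rest on sharp estimates for the probability that a random lattice avoids two wedges at once.
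\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical Motivation}
After an affine change of the energy scale, the spectrum of a quantum harmonic oscillator with $d+1$ degrees of freedom consists of the numbers
\[
m_0+m_1\omega_1+\dots+m_d\omega_d,\qquad m_0,\dots,m_d\in\ZZ_{\ge0},
\]
where the $\omega_i>0$ are ratios of frequencies. Berry and Tabor \cite{BT} found that this spectrum does not have the Poisson statistics expected of an integrable system. It is far more rigid. The window $[t-1,t)$ contains on the order of $t^d$ levels, yet the distances between neighboring levels take very few values. We ask how few, when the frequencies are generic.

Modulo $1$, the levels in this window are the numbers $m\cdot\omega$ with $m\in tR_\omega\cap\ZZ^d$, where
\begin{equation}\label{EQ:OSC}
R_\omega=\{x\in\RR^d: x_i\ge0,\ x\cdot\omega<1\}.
\end{equation}

\subsection{Mathematical Problem}
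Let $d\ge2$, let $R\subset\RR^d$ be a bounded convex set with nonempty interior, and let $1,\omega_1,\dots,\omega_d$ be rationally independent. The points $m\cdot\omega$ with $m\in tR\cap\ZZ^d$ divide the circle $\RR/\ZZ$ into arcs, whose lengths are the \emph{spacings} at time $t$. Let $D(t)$ be the number of distinct spacings at time $t$. Let $\wt D(t)$ be the number of distinct spacings that occur at some time in $[t,2t]$; for the oscillator this corresponds to the energy window $[t,2t]$. We study
\[
D^*(t)=\sup_{1\le t'\le t}D(t'),\qquad \wt D^*(t)=\sup_{1\le t'\le t}\wt D(t').
\]
Our results are unchanged if, at each time, the circle is cut open at some point and the arc containing that point is discarded.

To include (\ref{EQ:OSC}), we allow $R$ to be replaced in all theorems by $A(\omega)^{-1}R$, where $A$ is a smooth map from an open set of frequencies to the matrices of positive determinant. For the oscillator, $R$ is the standard simplex and $A(\omega)=\operatorname{diag}(\omega_1,\dots,\omega_d)$.

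\subsection{Previous Works}
For $d=1$ the three distance theorem gives $D(t)\le3$. Erd\H{o}s asked whether $D(t)$ is always unbounded when $R$ is a square; see Geelen and Simpson \cite{GS}. Boshernitzan and Dyson showed that it is bounded for badly approximable $\omega$. Their proof was published by Bleher, Homma, Ji, Roeder and Shen \cite{BHJRS}, who also constructed vectors with unbounded $D(t)$ and asked what happens when $\omega$ is not badly approximable. Berth\'e and Kim \cite{BK} found such vectors for which $D(t)$ stays bounded on the square. The study of algebraic frequencies in \cite{BHJRS} was extended to all number fields by Haynes and Roeder \cite{HR}.

These results concern sets of measure zero. For random $\omega$, Marklof \cite{M} proved limit theorems for the correlations of the sequence. Haynes and Marklof \cite{HM} showed that almost every $\omega$ satisfies
\[
\limsup_{t\to\infty}D(t)=\infty,\qquad \liminf_{t\to\infty}D(t)<\infty.
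\]
Their argument uses the density of an orbit and gives no rate. In the other direction, Haynes, Koivusalo, Sadun and Walton \cite[Theorem 1.2]{HKSW} obtained the almost sure bound $(\log t)^{d+1+\epsilon}$, stated in terms of patch frequencies in cut and project sets. The typical sizes of the spacings, as opposed to their number, were studied by Kim \cite{K2}. To our knowledge, the typical growth exponent of $D(t)$ was not known for any region with $d\ge2$.

\subsection{Main Results}
\begin{thm}\label{THM:CONVEX}
For every $d\ge2$, every $R$ and almost every $\omega$,
\[
(\log t)^{1/d-o(1)}\le D^*(t)\le(\log t)^{1/2+o(1)}.
\]
In particular, $D^*(t)=(\log t)^{1/2+o(1)}$ for every planar region and for the three-dimensional oscillator.
\end{thm}

In higher dimensions the exponent depends on the shape of $R$. Put
\[
\kb=4-\frac{2}{\lceil d/2\rceil},\qquad
\ko=\min\Big\{\kb,\ 3+\frac1{\lfloor d/2\rfloor}\Big\},\qquad
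\wt\kappa=3-\frac{2}{\lfloor d/2\rfloor+1}.
\]

\begin{thm}\label{THM:BOX}
Let $d\ge2$ and let $R$ be a parallelepiped. For almost every $\omega$,
\[
D^*(t)=(\log t)^{1/\kb+o(1)}.
\]
\end{thm}

\begin{thm}\label{THM:OSC}
Let $d\ge2$ and let $R$ be a simplex, or the region (\ref{EQ:OSC}). For almost every $\omega$:
\begin{enumerate}
\item[(a)] $\wt D^*(t)=(\log t)^{1/\wt\kappa+o(1)}$;
\item[(b)] $D^*(t)\ge(\log t)^{1/\ko-o(1)}$;
\item[(c)] $D^*(t)=(\log t)^{1/\ko+o(1)}$ if $d=2$ or $d\ge11$.
\end{enumerate}
\end{thm}

Thus the power of $\log t$ does not tend to zero as the dimension grows. It tends to $1/4$ for boxes and to $1/3$ for the oscillator. The same exponents govern the distribution at a fixed time.

\begin{thm}\label{THM:TAIL}
Let $\omega$ be random, with a smooth compactly supported density. In each case where the theorems above give $D^*(t)=(\log t)^{1/\kappa+o(1)}$, there is a constant $C$ such that
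\[
\PP(D(t)\ge N)=N^{-\kappa+o(1)}\qquad(N\to\infty),
\]
uniformly for $t\ge N^C$. For simplices, the same holds for $\wt D$ with exponent $\wt\kappa$.
\end{thm}

For the simplex with $3\le d\le10$ we do not determine the exponent of $D^*$. Since $D\le\wt D$, Theorem~\ref{THM:OSC} places it between $1/\ko$ and $1/\wt\kappa$.

\begin{quest}
Does Theorem~\ref{THM:OSC}(c) hold for $3\le d\le10$?
\end{quest}

As in \cite{MS,HM}, we view a spacing as an empty cylinder with a lattice point on each base. Section~\ref{SEC:LATTICES} reduces the theorems to estimates for random lattices. Sections~\ref{SEC:CONVEX}--\ref{SEC:OSC} prove the upper bounds. For boxes and simplices, each of the two lattice points sees an empty wedge, and we must bound the probability that both wedges are empty. We do this by slicing along short dual vectors, a method that Str\"ombergsson \cite{S} used for balls, cones and round cylinders. Section~\ref{SEC:LOWER} gives the matching constructions.

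\section{Spacings and Random Lattices}\label{SEC:LATTICES}

Put $n=d+1$. The letters $c,C$ denote positive constants that may change from line to line. They, and the constants implied by $\ll$ and $\asymp$, may depend on $R$. We write $|S|$ for volume, $S^\circ$ for the polar body, $\wh S=S-S$, and $\|\xi\|_S=\sup_{\wh S}|\xi|$ for the width of $S$ under a linear form $\xi$. For symmetric convex sets, $S\approx S'$ means $cS\subset S'\subset CS$.

\subsection{Random Lattices}
A \emph{random lattice} in $\RR^k$ is distributed according to the $\mathrm{SL}_k(\RR)$-invariant probability measure on the lattices of some fixed covolume $\Delta$. The \emph{load} of a set is its volume divided by $\Delta$. The dual $L^*$ of a random lattice $L$ is again random. We use four classical facts.

\smallskip\noindent
\textbf{(F1)} \emph{Siegel's formula} \cite{Si}. If $k\ge2$, the expected number of nonzero lattice points in a set equals its load. If $k=1$, we use instead that an interval of load less than $1$ containing $0$ contains no other lattice point.

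\smallskip\noindent
\textbf{(F2)} \emph{Unfolding} \cite{Si,W}; see also \cite{K1}. Let $1\le r<k$. For $F\ge0$, summing over the linear maps $\pi:\RR^k\to\RR^r$ with $\pi(L)=\ZZ^r$, we have
\[
\EE\sum_\pi F(\pi,L)=c_{k,r}\,\Delta^r\int\EE_\pi F(\pi,L)\,d\pi.
\]
Under $\EE_\pi$, the lattice $\Lambda=L\cap\ker\pi$ is random of covolume $\Delta\sqrt{\det\pi\pi^T}$, and, given $\Lambda$, the cosets $L\cap\pi^{-1}(e_i)$ are independent and uniform. For $r=1$ the sum is over primitive $\xi\in L^*$. Similarly, in a sum over the primitive sublattices $\Lambda\subset L$ of rank $r$, the span of $\Lambda$ is uniform, its covolume $\rho$ has intensity $c'_{k,r}\Delta^{-r}\rho^{k-1}d\rho$, and, given these, $\Lambda$ and $L/\Lambda$ are independent random lattices.

\smallskip\noindent
\textbf{(F3)} \emph{The flatness theorem} \cite{KL}. If a bounded open convex set $K$ misses a translate of $L$, then $\|\xi\|_K\le C$ for some primitive $\xi\in L^*$. By (F1), for $K$ of load $T$ this has probability $O(1/T)$.

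\smallskip\noindent
\textbf{(F4)} \emph{Convex geometry}; see \cite{G}. A symmetric convex body $S$ is $\approx$ an ellipsoid. Hence $|S||S^\circ|\asymp1$, and $|S|\asymp|S\cap V|\,|S/V|$ for each subspace $V$, where $S/V$ is the projection. Moreover $\#(L\cap CS)\ll\#(L\cap S)$. If $L\cap S$ spans $\RR^k$, then $\#(L\cap S)$ is at most a constant times the load of $S$.

\begin{lem}\label{LEM:COUNT}
Let $k\ge2$ and let $S$ be a symmetric convex body of load $T$. If $M\ge C\max(1,T)$, then
\[
\PP(\#(L\cap S)\ge M)\ll\max(T,T^{k-1})M^{-k}\ll TM^{-2}.
\]
In particular, $\#(L\cap S)$ has $L^{k-1}$-norm $O(\max(1,T))$.
\end{lem}
\begin{proof}
We may assume that $S$ is $\approx$ the unit ball, so that $\Delta\asymp1/T$. By (F4), $L\cap S$ spans a subspace $V$ of some dimension $1\le r<k$, and $L\cap V$ has covolume $O(1/M)$. By (F2) this has probability $O(T^rM^{-k})$.
\end{proof}

The next lemma lets us treat the number of lattice points in a body as if it were the load.

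\begin{lem}\label{LEM:SCALE}
Let $S$ be a symmetric convex body and $\Omega\subset S$. Write $\PP_T$ for the law of the random lattice for which $S$ has load $T$. For all $T>0$ and $M\ge2$,
\[
\frac1T\,\PP_T\big(L\cap\Omega=\emptyset,\ \#(L\cap S)\ge M\big)\ll\sum_{T'}\frac1{T'}\,\PP_{T'}(L\cap\Omega=\emptyset),
\]
where the sum is over those $T'\in\{T,2T,4T,\dots\}$ with $T'\ge cM$.
\end{lem}
\begin{proof}
We may assume $T<cM$. On the event in question, $V=\spn(L\cap S)$ has dimension $1\le r<k$, and $S\cap V$ has load $\gg M$ for $\Lambda=L\cap V$. Fix a small $\epsilon>0$. If $c$ is small enough, this load lies in $[T'/\epsilon,2T'/\epsilon)$ for one of the $T'$ in the sum.

Fix $r$ and $T'$. Let $X$ count the primitive sublattices $\Lambda$ of rank $r$ which miss $\Omega$, whose points in $S$ span $V=\spn\Lambda$, and for which $S\cap V$ has load in this range. By (F2),
\[
\EE_TX=(T/T')^r\,\EE_{T'}X\le(T/T')\,\EE_{T'}X.
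\]
Under $\PP_{T'}$, given such a $\Lambda$, the set $S/V$ has load $O(\epsilon)$ for $L/\Lambda$. So $L\cap S=\Lambda\cap S$ with conditional probability at least $1/2$. In that case $L$ misses $\Omega$, and $L$ determines $\Lambda$. Hence $\EE_{T'}X\le2\,\PP_{T'}(L\cap\Omega=\emptyset)$.
\end{proof}

\subsection{Gap Vectors}
Write points of $\RR^n$ as $(u,y)$, with $u\in\RR^d$ and $y\in\RR$.

\begin{defn}
A vector $v=(u,y)\in L$ with $y>0$ is a \emph{gap vector for $\lambda R$} if there are $x,x'\in\lambda\overline R$ with $x'=x+u$ such that $L$ misses the interior of the cylinder
\[
Z=(\lambda\overline R-x)\times[0,y].
\]
It is \emph{$\delta$-isolated} if $x$ can be chosen so that $0$ and $v$ are the only points of $L$ within distance $\delta$ of $Z$. Let $G(L)$ be the supremum over $\lambda\in[1,6]$ of the number of gap vectors for $\lambda R$. Let $\wt G(L)$ be the number of vectors that are gap vectors for at least one $\lambda\in[1,6]$.
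\end{defn}

Let $\mu$ be the law of the random unimodular lattice in $\RR^n$. We consider two properties of $R$. Each is required to hold for some constant $B\ge1$ and all large $N$.
\begin{enumerate}
\item[($U_\kappa$)] The set of $L$ such that $G(gL)\ge N$ for some $g\in\mathrm{SL}_n(\RR)$ with $\|g-1\|<N^{-B}$ has measure at most $N^{-\kappa+o(1)}$.
\item[($L_\kappa$)] The set of $L$ having at least $N$ gap vectors for $R$ that are $N^{-B}$-isolated and satisfy $1\le y\le N^B$ has measure $\gg N^{-\kappa}$.
\end{enumerate}
In ($\wt U_\kappa$) we replace $G$ by $\wt G$. In ($\wt L_\kappa$) we allow gap vectors for $\lambda R$, with $\lambda\in[1,3/2]$ depending on the vector. All four properties are invariant under affine changes of $R$.

\begin{prop}\label{PROP:TRANSFER}
Property ($U_\kappa$) implies $D^*(t)\le(\log t)^{1/\kappa+o(1)}$ for almost every $\omega$. In the setting of Theorem~\ref{THM:TAIL}, it implies $\PP(D(t)\ge N)\le N^{-\kappa+o(1)}$. Property ($L_\kappa$) implies the reverse inequalities. The same holds for $\wt D$ under ($\wt U_\kappa$) and ($\wt L_\kappa$).
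\end{prop}
\begin{proof}
With $A=A(\omega)$, consider the unimodular lattice
\[
L_t=\big\{\big(t^{-1}Am,\ t^d(m\cdot\omega+m_0)/\det A\big):(m,m_0)\in\ZZ^n\big\}.
\]
Each spacing at time $\lambda t$ gives a gap vector of $L_t$ for $\lambda R$, whose last coordinate is the rescaled spacing. Hence $D(t')\le G(L_t)$ and $\wt D(t')\le\wt G(L_t)$ for $t\le t'\le3t$. By rational independence, distinct vectors of $L_t$ have distinct last coordinates.

Let $\omega$ have a smooth compactly supported density $f$. Let $\phi$ be a smooth compactly supported function on the space of unimodular lattices. Then, for some fixed $\ell$ and all $1<t<t'$,
\begin{equation}\label{EQ:MIX}
\begin{aligned}
\EE\,\phi(L_t)&=\mu(\phi)+O\big(t^{-c}\|\phi\|_{C^\ell}\big),\\
\EE\,\phi(L_t)\phi(L_{t'})&=\mu(\phi)^2+O\big(\min(t,t'/t)^{-c}\|\phi\|_{C^\ell}^2\big).
\end{aligned}
\end{equation}
For constant $A$ this is a theorem of Bj\"orklund and Gorodnik \cite[Theorem 2.2]{BG}, extending work of Kleinbock and Margulis. Their error terms are proportional to $\|f\|_{C^\ell}$, uniformly for $f$ supported in a fixed compact set. For variable $A$, split $f$ by a partition of unity at scale $\rho$ and freeze $A$ on each piece. Freezing changes $\phi(L_t)$ by $O(\rho\|\phi\|_{C^1})$, and splitting multiplies the error terms by $\rho^{-O(1)}$. Taking $\rho$ to be a small negative power of $t$, or of $\min(t,t'/t)$, gives (\ref{EQ:MIX}) with a smaller $c$.

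Assume ($U_\kappa$). Take the complement of the set in ($U_\kappa$), remove the lattices having a nonzero vector shorter than $N^{-\kappa}$, and mollify the indicator function at scale $cN^{-B}$. We obtain $0\le\phi\le1$ that vanishes where $G\ge N$, with $\mu(\phi)\ge1-N^{-\kappa+o(1)}$ and $\|\phi\|_{C^\ell}\le N^{O(1)}$. Thus
\[
\PP(G(L_t)\ge N)\le N^{-\kappa+o(1)}+N^{O(1)}t^{-c}.
\]
This is the tail bound. For the almost sure bound, apply the Borel--Cantelli lemma with $t=e^i$ and $N=i^{1/\kappa+\epsilon}$.

Assume ($L_\kappa$) and put $\delta=N^{-B}$. Remove the same lattices from the set in ($L_\kappa$) and mollify at scale $N^{-4B}$. This gives $0\le\phi\le1$ with $\mu(\phi)\gg N^{-\kappa}$. Let $R^+$ be the dilate of $R$ by $1+c\delta$ about an interior point. It lies within $\delta/4$ of $R$ and contains the $c'\delta$-neighborhood of $R$. If $\phi(L_t)>0$, then $L_t$ has at least $N$ vectors $v$ with the following property: for all $x$ in some ball of radius $\gg\delta$ in $R^+$, the lowest point of $L_t$ in $(R^+-x)\times(0,\infty)$ is $v$. The grid $t^{-1}A\ZZ^d$ has mesh $O(1/t)$. So for $t\ge N^C$ each such $v$ gives the length of many arcs at time $(1+c\delta)t$, and
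\[
\phi(L_t)>0\quad\Longrightarrow\quad D\big((1+c\delta)t\big)\ge N,
\]
wherever the circle is cut. Under ($\wt L_\kappa$) we get $\wt D(t)\ge N$ in the same way. The tail bound now follows from (\ref{EQ:MIX}).

Finally, let $J$ be a power of $2$ and $N=J^{(1-3\epsilon)/\kappa}$. Let $\log t_i$ run through a progression of step $J^\epsilon$ in $[J,2J]$, and put $X=\sum_i\phi(L_{t_i})$. By (\ref{EQ:MIX}), $\EE X\gg J^{2\epsilon}$ and $\operatorname{Var}X\le\EE X+o(1)$. So $\PP(X=0)\ll J^{-2\epsilon}$, which is summable over powers of $2$. Almost surely $D^*(2e^{2J})\ge N$ for all large $J$, and likewise for $\wt D^*$.
\end{proof}

\subsection{First Reductions}\label{SUB:RED}
We will prove ($U_\kappa$) and ($\wt U_\kappa$) only with $\kappa<4$, so events of probability $O(N^{-4})$ are \emph{negligible}. The constant $B$ is chosen last.

By (F1) and (F3), it is negligible that some $gL$ has a gap vector with $y<N^{-5}$ or $y>N^5$. The other gap vectors fall into $O(\log N)$ ranges $Y\le y<2Y$. We fix one range and divide the last coordinate by $Y$. Thus, in Sections~\ref{SEC:CONVEX}--\ref{SEC:OSC}, the lattice $L$ has covolume $1/Y$, the gap vectors satisfy $1\le y<2$, and $\|g-1\|\le N^{-B+O(1)}$.

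\section{The General Convex Case}\label{SEC:CONVEX}

For a convex body $K$ and a unit vector $e$, let $C_K(e,h)$ be the cap $\{z\in K:e\cdot z\ge\max_{z'\in K}e\cdot z'-h\}$. Take $K=\overline R\times[0,1]$, and let $S(e,h)$ be the difference body of $C_K(e,h)-C_K(-e,h)$. The latter set lies in $C_{\wh K}(e,2h)$. By Lemma~\ref{LEM:CAPS} of the Appendix, for $0<h\ll1$,
\begin{equation}\label{EQ:CAPS}
|S(e,h)|\ll h,\qquad\int_{|e|=1}|S(e,h)|^2\,de\ll h^{d+2}.
\end{equation}
Note that $S(e,h)$ contains a ball of radius $\gg h$.

\begin{prop}\label{PROP:CONVEX}
Every $R$ satisfies ($U_2$).
\end{prop}
\begin{proof}
Suppose that $gL$ has $\gg N/\log N$ gap vectors for $\lambda R$ with $1\le y<2$. Then $L$ misses a ball of radius $\gg1$, so there is a primitive $\xi\in L^*$ with $|\xi|\le C$. Outside a negligible event, $|\xi|\ge N^{-5}$. Put $e=\xi/|\xi|=(e',e'')\in\RR^d\times\RR$ and $\Lambda=L\cap\ker\xi$.

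For each gap vector $v$, consider the points $(x,0)$ and $(x',y)$ of the cylinder $\lambda\overline R\times[0,y]$. For each point, record which of the two supporting hyperplanes normal to $e$ is nearer. Record the least number $h=2^iN^{-10}$, $i\ge0$, that bounds both distances to these hyperplanes. Record also the integer $\xi(g^{-1}v)=O(1)$. At least $M\asymp N/\log^2N$ gap vectors have the same record. The displacements caused by $g$ are much smaller than $h$, so they affect only the constants in the next two observations.

First, $\#(\Lambda\cap CS(e,h))\ge M$. Indeed, take two gap vectors with the same record. Their points $x$ lie in one cap of $\lambda\overline R$ on which $e'$ varies by at most $h$, and so do their points $x'$. Hence their difference $(u,y)$ satisfies $(u,0)\in CS(e,h)$ and $|e'\cdot u|\ll h$. Since the values of $\xi$ agree, $|y|\ll\min(1,h/|e''|)$, and so $(0,y)\in CS(e,h)$.

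Second, if $h>N^{-10}$, then $\Lambda$ misses a ball of radius $\gg h$ in $\ker\xi$. Indeed, one of the two points is at distance more than $h/2$ from both supporting hyperplanes. The cylinder then contains a ball of radius $\gg h$ centered on the parallel hyperplane through that point.

Now condition on $\xi$ as in (F2). Put
\[
T_0=\frac{Yh^d}{|\xi|},\qquad T_1=\frac{Y|S(e,h)|}{h|\xi|}.
\]
Up to constants, these are the loads for $\Lambda$ of the ball and of $S(e,h)\cap\ker\xi$. If $T_1\le cM$, the first observation and Lemma~\ref{LEM:COUNT} bound the conditional probability by $O(T_1/M^2)$. If $T_1>cM$, the second observation and (F3) bound it by $O(1/T_0)=O(T_1^2/(T_0M^2))$. This also holds for $h=N^{-10}$, since then $T_0\le1$. By (F2) and (\ref{EQ:CAPS}), the total probability for given $Y$ and $h$ is
\[
\ll\frac1{YM^2}\int_{|\xi|\le C}\Big(T_1+\frac{T_1^2}{T_0}\Big)d\xi
=\frac1{M^2}\int_{|\xi|\le C}\Big(\frac{|S(e,h)|}{h}+\frac{|S(e,h)|^2}{h^{d+2}}\Big)\frac{d\xi}{|\xi|}\ll\frac1{M^2}.
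\]
There are $O(\log^2N)$ pairs $(Y,h)$.
\end{proof}

\section{The Box Case}\label{SEC:BOX}

\subsection{Wedges}
\begin{defn}
A \emph{wedge of type $(p,q)$}, in a space of dimension $p+q+1$, is a set which in some linear coordinates has the form
\[
Q=\{0<z_i<1\ (0\le i\le p),\quad|w_j|<1\ (1\le j\le q)\}.
\]
Its \emph{edge} is $E=\{z=0,\ |w_j|<1\ (1\le j\le q)\}$.
\end{defn}

\begin{lem}\label{LEM:CUT}
Let $Q$ have load $T$ for $L$, and let $\xi=\sum\alpha_iz_i+\sum\beta_jw_j$ be primitive in $L^*$, with $h=\max|\beta_j|>0$. Suppose $0<r_i\ll1$ and $r_i|\alpha_i|\ll h$. Then $Q\cap\ker\xi$ contains a wedge $Q_1$ of type $(p,q-1)$, with edge $\approx E\cap\ker\xi$ and with
\[
\wh Q_1\approx\{|z_i|\le r_i,\ |w_j|\le1\}\cap\ker\xi.
\]
Its load for $L\cap\ker\xi$ is $\asymp Tr_0\cdots r_p/h$. In particular, the choice $r_i=h/\|\xi\|_Q$ gives load
\begin{equation}\label{EQ:CUT}
\asymp T\,\|\xi\|_E^{\,p}\,\|\xi\|_Q^{-p-1}.
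\end{equation}
\end{lem}
\begin{proof}
Say $|\beta_1|=h$, and use the coordinates other than $w_1$ on $\ker\xi$. There, the conditions $0<z_i<cr_i$ and $|w_j|<c$ for $j\ge2$ force $|w_1|<1$. They define $Q_1$. In these coordinates the covolume of $L\cap\ker\xi$ is $h$ times that of $L$.
\end{proof}

\begin{lem}\label{LEM:ONE}
If $Q$ is a wedge of type $(p,q)$ and load $T$, with $p\ge1$, then
\[
\PP(L\cap Q=\emptyset)\ll T^{-1-q/p}\log^q(2+T).
\]
\end{lem}
\begin{proof}
We may assume $T\ge1$. The case $q=0$ is (F3). For $q\ge1$, apply (F3), (F2), (\ref{EQ:CUT}) and induction on $q$. The probability is
\[
\ll\frac{\log^{q-1}(2+T)}{T}\int_0^Ch^{q-1}\min\big\{1,(Th^p)^{-1-(q-1)/p}\big\}\,dh.
\]
Splitting at $h=T^{-1/p}$ shows that the integral is $O(T^{-q/p}\log(2+T))$.
\end{proof}

The next lemma is the main estimate. We write $\lessapprox$ for an inequality that holds up to a bounded power of $\log X$, with $X$ specified in each case, and we put $w_+=\max(w,0)$.

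\begin{lem}\label{LEM:TWO}
Let $Q_1,Q_2\subset\RR^k$ be wedges of types $(p_i,q_i)$, with $p_i,q_i\ge1$, whose edges $E_1,E_2$ span independent subspaces. Let $K$ be a symmetric convex body and $H\ge1$ a number such that
\[
K\subset C\wh Q_1,\qquad Q_2\subset CHK,\qquad K\cap\spn(E_1,E_2)\subset C(E_1+H^{-1}E_2).
\]
Suppose that either $q_1+q_2=k-2$ and $H=1$, or $q_1+q_2=k-3$. Let $T_1$ and $T_2$ be the loads of $K$ and $Q_2$, and put $w=q_2/p_2$. Then, with $X=2+T_1+T_2+H$,
\[
\PP\big(L\cap(Q_1\cup Q_2)=\emptyset\big)\lessapprox T_1^{-1-q_1/p_1}\,T_2^{-w}\,H^{(w-1)_+}.
\]
\end{lem}
\begin{proof}
For $T_2\le1$ this follows from Lemma~\ref{LEM:ONE}, so let $T_2>1$. If $L$ misses $Q_1$, there is a primitive $\xi\in L^*$ with $\|\xi\|_{Q_1}\le C$, and then $\xi\in CK^\circ$. By (F2), the probability is $\ll1/T_1$ times the average over $\xi\in CK^\circ$ of $P(\xi)$. Here $P(\xi)$ is the conditional probability of the event if $\|\xi\|_{Q_1}\le C$, and is $0$ otherwise.

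Put $\nu_i=\|\xi\|_{E_i}$ and $\nu=\|\xi\|_{Q_2}\ll H$. By (F4), the restriction of a uniform $\xi\in CK^\circ$ to $W=\spn(E_1,E_2)$ has density $\ll1/|(K\cap W)^\circ|$. By the third hypothesis, therefore,
\begin{equation}\label{EQ:ALIGN}
\frac{|\{\xi\in CK^\circ:\nu_1\le\gamma_1,\ \nu_2\le\gamma_2\}|}{|K^\circ|}\ll\gamma_1^{q_1}(\gamma_2/H)^{q_2}.
\end{equation}
We may thus discard the $\xi$ with $\min(\nu_1,\nu_2)<X^{-C}$. Summing (\ref{EQ:ALIGN}) over dyadic ranges shows that the remaining $\xi$ with $\nu_1\le C$ contribute $\lessapprox1$ to the average of $\nu_1^{-q_1}(H/\nu_2)^{q_2}$. It suffices to prove
\begin{equation}\label{EQ:GOAL}
P(\xi)\lessapprox T_1^{-q_1/p_1}T_2^{-w}H^{(w-1)_+}\cdot\nu_1^{-q_1}(H/\nu_2)^{q_2}.
\end{equation}

Let $\Lambda=L\cap\ker\xi$, and let $A_i$ be the event that $\Lambda$ misses $Q_i$. For a wedge of type $(p_i,q_i-1)$, the exponent in Lemma~\ref{LEM:ONE} is $(k-2)/p_i$. So (\ref{EQ:CUT}) gives
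\begin{equation}\label{EQ:AI}
\PP(A_1)^{q_1/(k-2)}\lessapprox T_1^{-q_1/p_1}\nu_1^{-q_1},\qquad
\PP(A_2)^{q_2/(k-2)}\lessapprox T_2^{-w}\nu_2^{-q_2}\nu^{q_2+w}.
\end{equation}
If $q_1+q_2=k-2$ and $H=1$, then (\ref{EQ:GOAL}) follows from H\"older's inequality.

If $q_1+q_2=k-3$, we also use the other cosets of $\Lambda$ in $L$. Let $O=\{\xi':\|\xi'\|_{Q_2}\le C\}$, with the constant of (F3). Let $O'$ be its image under restriction to $\ker\xi$, and put $\mathcal N=\#(\Lambda^*\cap O')\ge1$. We claim that
\[
\PP(L\cap Q_2=\emptyset\mid\xi,\Lambda)\ll\mathcal N/\nu.
\]
This is trivial if $\xi\in O$. Otherwise, if $L$ misses $Q_2$, some element of $L^*\cap O$ restricts to a nonzero $\chi\in\Lambda^*\cap O'$. By (F2), the extensions of a given $\chi\neq0$ that lie in $L^*$ form a uniformly distributed coset of $\ZZ\xi$ in the line of all extensions. That line meets $O$ in a segment of length $O(|\xi|/\nu)$. This proves the claim.

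By (F4), $O'$ has load $\asymp\nu/T_2$ for $\Lambda^*$. By Lemma~\ref{LEM:COUNT}, the $L^{k-2}$-norm of $\mathcal N$ is $O(\max(1,\nu/T_2))$. H\"older's inequality with three factors now gives
\[
P(\xi)\ll\PP(A_1)^{q_1/(k-2)}\,\PP(A_2)^{q_2/(k-2)}\max(1/\nu,1/T_2).
\]
If $\nu\le T_2$, then (\ref{EQ:GOAL}) follows from (\ref{EQ:AI}) and $\nu^{q_2+w-1}\ll H^{q_2+w-1}$. If $\nu>T_2$, then $T_2\ll H$, so $1/T_2\ll T_2^{-w}H^{(w-1)_+}$. In this case (\ref{EQ:GOAL}) follows by using $\PP(A_2)\le1$ and $\nu_2\ll H$.
\end{proof}

\subsection{Complementary Wedges}
Note that $\kb$ is the minimum of $d(d-1)/(ab)$ over positive integers with $a+b=d$.

\begin{lem}\label{LEM:CUBE}
Let $\{1,\dots,d\}=I\sqcup J$ and $S=(-1,1)^n$. Put
\[
Q=S\cap\{y>0,\ u_i>0\ (i\in I)\},\qquad Q'=S\cap\{y>0,\ u_j>0\ (j\in J)\}.
\]
For a random lattice of any covolume, and with $X=M\ge2$,
\[
\PP\big(L\cap(Q\cup Q')=\emptyset,\ \#(L\cap S)\ge M\big)\lessapprox M^{-\kb}.
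\]
\end{lem}
\begin{proof}
Let $a=|I|$ and $b=|J|$. If $ab=0$, the event forces a nonzero lattice point with $y=0$, and so has probability zero. Otherwise, by Lemma~\ref{LEM:SCALE}, it suffices to show that when $S$ has load $T\ge2$, the probability of missing both wedges is $\lessapprox T^{-d(d-1)/(ab)}$, with $X=T$. If $a=1$ or $b=1$, this is Lemma~\ref{LEM:ONE}.

Let $a,b\ge2$. By (F3) there is a primitive $\xi=(\xi_I,\xi_J,\xi_y)\in L^*$ with $|\xi|\le C$. By symmetry, it is enough to treat the $\xi$ with $h=|\xi_J|\ge h'=|\xi_I|$. Apply Lemma~\ref{LEM:CUT} to $Q$ with $r_i=1$ for $i\in I$ and $r_y=h$. Apply it to $Q'$ with $r_j=h'/h$ for $j\in J$ and $r_y=h'$. We get wedges $Q_1,Q_2\subset\ker\xi$ of types $(a,b-1)$ and $(b,a-1)$, with loads $\asymp T$ and $\asymp T(h'/h)^b$. Their edges are $\approx$ unit balls in orthogonal subspaces, and $Q_2\subset C\wh Q_1$. So Lemma~\ref{LEM:TWO} applies with $k=d$, $K=\wh Q_1$ and $H=1$. By (F2), the probability is
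\[
\lessapprox T^{-2-\frac{b-1}a-\frac{a-1}b}\int_{|\xi|\le C}\big(|\xi_J|/|\xi_I|\big)^{a-1}d\xi\ll T^{-d(d-1)/(ab)}.\qedhere
\]
\end{proof}

\begin{prop}\label{PROP:BOX}
A parallelepiped satisfies ($U_{\kb}$).
\end{prop}
\begin{proof}
We may take $R=[0,1]^d$. For a gap vector of $gL$ for $\lambda R$, let $\rho_i$ and $\rho_i'$ be the distances from $x_i$ and $x_i'$ to $\{0,\lambda\}$. Let $\sigma_i$ be the least power of $2$ that is at least $\max(\rho_i,\rho_i',N^{-20})$. Put $I=\{i:\rho_i\le\rho_i'\}$, and let $J$ be its complement. Classify the gap vectors by $I$, by the $\sigma_i$, and by the endpoints nearest to the $x_i$ and $x_i'$. There are $(\log N)^{O(1)}$ classes. So it suffices to bound the probability that a given class has $M=N/(\log N)^{C}$ members.

Differences of members of a class lie in the box $|u_i|\le4\sigma_i$, $|y|\le1$. If some $\sigma_i\le2N^{-20}$, it is negligible that $L$ has a nonzero point in twice this box. So assume otherwise. The lattice $gL$ misses the interior of $(\lambda R-x)\times(0,1)$. Reflecting the empty cylinder by $z\mapsto v-z$, we see that it also misses the interior of $(x'-\lambda R)\times(0,1)$. In the first set $u_j$ ranges over $(-\sigma_j/2,\sigma_j/2)$ for $j\in J$, and in the second $u_i$ ranges over $(-\sigma_i/2,\sigma_i/2)$ for $i\in I$. Each other coordinate ranges over an interval of length $1/2$ with endpoint $0$. After dividing each $u_i$ by $\pm c\sigma_i$, the two sets contain the wedges of Lemma~\ref{LEM:CUBE}.

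If $gL$ misses these wedges and $L$ does not, then $L$ has a nonzero point within $N^{-B+O(1)}$ of their boundaries. This is negligible for large $B$, by (F1). Also $\#(L\cap S)\gg M$, by (F4). Now apply Lemma~\ref{LEM:CUBE}.
\end{proof}

\section{The Oscillator Case}\label{SEC:OSC}

\subsection{Classes of Gap Vectors}
Let $R$ be a simplex. In barycentric coordinates, $\lambda\overline R=\{x_i\ge0,\ x_0+\dots+x_d=\lambda\}$, and $u$ has coordinates $u_0,\dots,u_d$ with sum $0$. For a gap vector of $gL$, put
\[
I=\{i:x_i\le x_i'\},\qquad J=\{j:x_j>x_j'\},\qquad\tau_0=\sum_i\min(x_i,x_i').
\]
Let $\sigma_i$ and $\tau$ be the least powers of $2$ that are at least $\max(x_i,x_i',N^{-20})$ and $\max(\tau_0,N^{-20})$. Let $i_0$, $j_0$ and $l$ be indices maximizing $x_i'$, $x_i$ and $\min(x_i,x_i')$, respectively. Classify the gap vectors by $I,\sigma_i,\tau,i_0,j_0,l$. As before, we fix a class with $M=N/(\log N)^C$ members. Since $|u_i|\le\sigma_i$, we may assume that all $\sigma_i>2N^{-20}$. We pass from $gL$ to $L$ as in Proposition~\ref{PROP:BOX}.

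Suppose $\tau\ge1/n$. Then $x_l,x_l'\gg1$. In the $d$ coordinates $\pm u_i/(c\sigma_i)$ with $i\ne l$, we obtain the situation of Lemma~\ref{LEM:CUBE}, whether or not $\lambda$ is the same for all members. Such a class contributes $N^{-\kb+o(1)}$, which is admissible since $\kb\ge\max(\ko,\wt\kappa)$.

From now on let $\tau<1/n$. Then $i_0\in I$, $j_0\in J$, and $\sigma_{i_0},\sigma_{j_0}\asymp1$. Put $a=|I|$ and $b=|J|$, so that now $a+b=d+1$. We use the coordinates
\[
z=(u_i/\sigma_i)_{i\in I\setminus\{i_0\}},\qquad z'=(u_j/\sigma_j)_{j\in J\setminus\{j_0\}},\qquad s=\sum_{i\in I}u_i,\qquad y,
\]
and write $1/T$ for the covolume of $L$ in them. The class lies in a bounded set. The lattice $L$ misses the wedges
\begin{align*}
Q&=\{0<u_i<c\sigma_i\ (i\in I),\ \ 0<y<1,\ \ |z'|_\infty<c\},\\
Q'&=\{-c\sigma_j<u_j<0\ (j\in J),\ \ 0<y<1,\ \ |z|_\infty<c\}.
\end{align*}
Their types are $(a,b-1)$ and $(b,a-1)$, and both difference bodies are $\approx$ the unit cube. Hence there is a primitive $\xi=(\xi_z,\xi_{z'},\xi_s,\xi_y)\in L^*$ with $|\xi|\le C$. Put
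\begin{equation}\label{EQ:BETA}
\beta=1+\frac{b-1}a+\frac{a-1}b=\frac{d(d+1)}{ab}-1.
\end{equation}
The minimum of $\beta$ is $\wt\kappa$, attained at $a=\lfloor d/2\rfloor+1$.

\subsection{Long Windows}
\begin{prop}\label{PROP:LONG}
A simplex satisfies ($\wt U_{\wt\kappa}$).
\end{prop}
\begin{proof}
We show that the class contributes $N^{-\beta+o(1)}$. By Lemma~\ref{LEM:SCALE}, it suffices to show that for any $T\ge2$ the probability of missing $Q\cup Q'$ is $\lessapprox T^{-\beta}$, with $X=T$. If $a=1$ or $b=1$, this is Lemma~\ref{LEM:ONE}. Otherwise, given $\xi$, (\ref{EQ:CUT}) and Lemma~\ref{LEM:ONE} give the two bounds $(T|\xi_{z'}|^a)^{-(d-1)/a}$ and $(T|\xi_z|^b)^{-(d-1)/b}$. Their geometric mean with weights $\frac{b-1}{d-1}$ and $\frac{a-1}{d-1}$ is
\[
T^{1-\beta}\,|\xi_{z'}|^{-(b-1)}\,|\xi_z|^{-(a-1)}.
\]
Integrate this against $d\xi/T$, using the trivial bound where $|\xi_z|$ or $|\xi_{z'}|$ is less than $T^{-\beta}$.
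\end{proof}

\subsection{Unit Windows}
\begin{prop}\label{PROP:UNIT}
If $d\ge11$, a simplex satisfies ($U_\kappa$) with $\kappa=\ko=3+1/\lfloor d/2\rfloor$.
\end{prop}
\begin{proof}
If $\min(a,b)\le2$, then $\beta\ge d/2>\kappa$ and the previous proof suffices. So let $a,b\ge3$. Now $\lambda$ is common to the class, and $s=\lambda-\tau_0$ for each member. Hence
\begin{equation}\label{EQ:THIN}
\#\big(L\cap\{|z|,|z'|,|y|\le C,\ |s|\le C\tau\}\big)\ge M.
\end{equation}
This is negligible if $\tau\le2N^{-20}$, so we may assume $\tau\asymp\tau_0$. Then $x_l,x_l',\sigma_l\gg\tau$. We may also discard the $\xi$ with $\min(|\xi_z|,|\xi_{z'}|)<N^{-C}$.

\smallskip\noindent
\emph{Step 1: the wedges in $\ker\xi$.} Put
\[
\nu=\max(|\xi_z|,|\xi_{z'}|,|\xi_s|),\qquad\delta_1=|\xi_{z'}|/\nu,\qquad\delta_2=|\xi_z|/\nu.
\]
Call $\xi$ \emph{exceptional} if $\max(\delta_1,\delta_2)\le c_0\tau$, where $c_0$ is a small constant. In that case redefine $\delta_1=\tau$ if $l\in I$, and $\delta_2=\tau$ if $l\in J$. The roles of $Q$ and $Q'$ are symmetric, so we may assume $\delta_1\ge\delta_2$. Then $\tau\ll\delta_1\le1$ in all cases. Put $\eta=\max(|\xi_y|,\nu\delta_1)$, $T_*=T/\eta$, and
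\[
[r,r',r'']=\{|z|\le r,\ |z'|\le r',\ |s|\le r'',\ |y|\le\nu r''/\eta\}\cap\ker\xi.
\]
Consider the three bodies
\[
S=[1,1,\delta_1],\qquad K=[\delta_1,1,\delta_1],\qquad K'=[1,\delta_2,\delta_2].
\]
Before the intersection with $\ker\xi$, their widths under $\xi$ are $\asymp\nu\delta_1$, $\nu\delta_1$ and $\nu\delta_2$. So their loads for $\Lambda=L\cap\ker\xi$ are, up to constants,
\[
T_*\delta_1,\qquad T_1=T_*\delta_1^a,\qquad T_2=T_*\delta_2^b.
\]
The form $\xi$ takes $O(1)$ values on the points in (\ref{EQ:THIN}). The difference of two points with the same value satisfies $\eta|y|\ll\nu\delta_1$. Hence $\#(\Lambda\cap CS)\gg M$.

Let $E_1$ and $E_2$ be the unit balls of the intersections of $\ker\xi$ with the $z'$-space and the $z$-space. By Lemma~\ref{LEM:CUT}, $\Lambda$ misses a wedge $Q_2$ of type $(b,a-2)$, with edge $\approx E_2$ and $\wh Q_2\approx K'$. We claim that $\Lambda$ also misses a wedge $Q_1$ of type $(a,b-2)$, with edge $\approx E_1$ and
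\begin{equation}\label{EQ:Q1}
cK\subset\wh Q_1\subset CS.
\end{equation}
If $\xi$ is not exceptional, Lemma~\ref{LEM:CUT} gives this with $\wh Q_1\approx K$.

If $\xi$ is exceptional, then $l\in I$, $\delta_1=\tau$ and $\nu=|\xi_s|$. Since $x_l\gg\tau$, we may replace the condition on $u_l$ in $Q$ by $|u_l|<c\tau$, and obtain an empty wedge of type $(a-1,b)$. In the coordinates $(u_i)_{i\in I},z',y$, the coefficient of $u_l$ in $\xi$ is $\xi_s+O(|\xi_z|/\sigma_l)$, which has size $\asymp\nu$ if $c_0$ is small. So Lemma~\ref{LEM:CUT} applies with $h\asymp\nu\tau$, $r_i=\tau$ and $r_y=\nu\tau/\eta$. It gives a wedge of type $(a-1,b-1)$ whose difference body is
\[
\approx\{|u_i|\le\sigma_i\tau\ (i\in I\setminus\{l\}),\ |u_l|\le\tau,\ |z'|\le1,\ |y|\le\nu\tau/\eta\}\cap\ker\xi.
\]
This body satisfies (\ref{EQ:Q1}). The section $u_l=0$ of the edge is $\approx E_1$. Hence the half $u_l>0$ of this wedge contains a wedge $Q_1$ as claimed.

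\smallskip\noindent
\emph{Step 2: the probability.} The forms $\xi$ with $\delta_1,\delta_2,\eta$ in given dyadic ranges fill a volume $O(\delta_1^{b-1}\delta_2^{a-1}\eta)$, and there are $O(\log^3N)$ such ranges. Keep the shapes fixed and let the covolume of $\Lambda$ vary with $T_*$. Let $P$ be the probability that $\Lambda$ misses $Q_1\cup Q_2\subset CS$. By (F2) and Lemma~\ref{LEM:SCALE}, it suffices to prove that
\begin{equation}\label{EQ:PI}
\delta_1^{b-1}\delta_2^{a-1}\,T_*^{-1}P\lessapprox(T_*\delta_1)^{-\kappa}
\end{equation}
whenever $T_*\delta_1\gg M$, with $X=T_*$.

Lemma~\ref{LEM:ONE} gives $P\lessapprox T_2^{-(d-1)/b}$. Since $P\le1$, this implies
\begin{equation}\label{EQ:P1}
P\lessapprox T_2^{-(a-1)/b}.
\end{equation}
Lemma~\ref{LEM:TWO} applies with $k=d$, $H=1/\delta_1$ and $w=(a-2)/b$, because $(b-2)+(a-2)=d-3$. It gives $P\lessapprox T_1^{-(d-1)/a}T_2^{-w}\delta_1^{-(w-1)_+}$. Take the geometric mean of this bound, with weight $1-1/b$, and of $T_2^{-(d-1)/b}$, with weight $1/b$. We obtain
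\begin{equation}\label{EQ:P2}
P\lessapprox T_1^{-\frac{(b-1)(d-1)}{ab}}\,T_2^{-(a-1)/b}\,\delta_1^{-(w-1)_+}.
\end{equation}
When either bound is inserted in (\ref{EQ:PI}), $\delta_2$ cancels.

\smallskip\noindent
\emph{Step 3: the exponents.} Write $\delta_1=T_*^{-\chi}$, so that the right side of (\ref{EQ:PI}) is $T_*^{-\kappa(1-\chi)}$. For $0\le\chi\le1/a$, (\ref{EQ:P2}) bounds the left side by $T_*^{-F(\chi)}$, where
\[
F(\chi)=1+\frac{a-1}b+(b-1)\chi+\frac{(b-1)(d-1)}{ab}(1-a\chi)-(w-1)_+\chi.
\]
Since $F$ is affine, it is enough to check $F(\chi)\ge\kappa(1-\chi)$ at the endpoints.

We have $F(0)=(d^2-b+1)/(ab)$. The inequality $F(0)\ge16/5$ is equivalent to
\[
16b^2-(16d+21)b+5d^2+5\ge0.
\]
This holds because the discriminant $-64d^2+672d+121$ is negative for $d\ge11$. Moreover $16/5\ge\kappa$.

At the other endpoint put $a'=a-1$, so that $a'+b=d$. Then $F(1/a)=\beta-(w-1)_+/a$, and
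\[
\frac{F(1/a)}{1-1/a}=3+\frac{(b-a')^2+\min(a',b+1)}{a'b}\ge3+\frac{\max(a',b)}{a'b}\ge\kappa.
\]

Finally, for $\chi\ge1/a$, (\ref{EQ:P1}) bounds the left side of (\ref{EQ:PI}) by $T_*^{-\beta}$, and $\beta\ge F(1/a)\ge\kappa(1-\chi)$.
\end{proof}

\section{Lattices with Many Spacings}\label{SEC:LOWER}

\subsection{A Criterion}
Let $Y$ be large, let $L\subset\RR^n$ be a random lattice of covolume $1/Y$, and put $\delta=Y^{-2}$. Write $Z^\delta$ for the $\delta$-neighborhood of the cylinder $Z=(\lambda\overline R-x)\times[0,y]$.

\begin{lem}\label{LEM:LOWER}
Fix $1\le r\le d$ and a compact set of surjective linear maps $\RR^n\to\RR^r$. There is $\epsilon_0>0$ with the following property. Let $\Xi$ be a subset of this set and let $N\ge1$. Suppose that for each $\pi\in\Xi$ there is a bounded convex set $W\subset\pi^{-1}(e_1)$ of $(n-r)$-volume at least $N/Y$ such that, for each $v=(u,y)\in W$, we have $1/2\le y\le2$ and can choose $\lambda$ and $x$ with
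\begin{enumerate}
\item[(i)] $x,\,x+u\in\lambda\overline R$ and $\pi(Z^\delta)\cap\ZZ^r=\{0,e_1\}$;
\item[(ii)] the fibers of $Z^\delta$ over $0$ and $e_1$ have volume at most $\epsilon_0/Y$.
\end{enumerate}
Then, with probability $\gg Y^{-r}|\Xi|$, the lattice $L$ has $\gg N$ gap vectors that are $\delta$-isolated, each for its chosen $\lambda$.
\end{lem}
\begin{proof}
Condition on $\pi$ as in (F2). Then $\Lambda=L\cap\ker\pi$ has covolume $\asymp1/Y$, and $W$ has load $M\gg N$. Given that a point $v\in W$ belongs to $L$, the lattice $\Lambda$ is still random. By (i), (ii) and (F1), $v$ is then a $\delta$-isolated gap vector with probability at least $1/2$. So the number $X$ of such vectors in $W$ has mean at least $M/2$. Also $\EE X^2\le\EE\,\#(L\cap W)^2\ll M^2$, by (F1), or directly if $W$ is an interval. By the Paley--Zygmund inequality, $X\ge M/4$ with probability $\gg1$.

With probability $1-O(1/Y)$, the lattice $\Lambda^*$ has no nonzero vector of length at most $C$. In that case every $\pi'\in\Xi$ with $\pi'(L)=\ZZ^r$ vanishes on $\Lambda$. So $\pi'$ is the product of a bounded integer matrix and $\pi$, and there are $O(1)$ such maps. The lemma now follows from (F2).
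\end{proof}

Multiplying the last coordinate by $Y$ makes $L$ unimodular and preserves $\delta$-isolation. So if $\lambda=1$, $N$ is comparable to a positive power of $Y$, and $Y^{-r}|\Xi|\gg N^{-\kappa}$, the lemma gives ($L_\kappa$). If $\lambda$ varies in $[1,3/2]$, it gives ($\wt L_\kappa$).

\subsection{Three Constructions}
The first construction is a quantitative version of one in \cite[Section 2]{HM}.

\begin{prop}\label{PROP:L1}
Every $R$ satisfies ($L_d$).
\end{prop}
\begin{proof}
Choose a supporting hyperplane that meets $\overline R$ in a single point, and take the $u_1$-axis parallel to it. Chords in this direction are short near that point. So there are interior points $x^{(1)},x^{(2)}$ whose chords have different lengths $\ell_1<\ell_2$. Fix a small $\epsilon>0$, and let $\Xi$ be a small fixed neighborhood of the map
\[
(u,y)\mapsto(y+\epsilon u_1,\ \epsilon u_2,\ \dots,\ \epsilon u_d).
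\]
For $\pi\in\Xi$, the set $\pi^{-1}(e_1)$ is a line $\{(u_*+\ell e_*,\ y_*-\epsilon_*\ell):\ell\in\RR\}$, where $u_*,e_*,y_*,\epsilon_*$ are close to $0,e_1,1,\epsilon$.

For $\bar x$ in the segment $[x^{(1)},x^{(2)}]$, let $x$ be the initial point of the chord through $\bar x$ in the direction $e_*$. Let $x'$ be the final point of the parallel chord through $\bar x+u_*$. Then $x'-x=u_*+\ell e_*$. By continuity, $\ell$ takes every value in a fixed subinterval of $(\ell_1,\ell_2)$. Let $W$ be the corresponding segment of the line.

Condition (i) holds with $\lambda=1$, because $\pi(Z^\delta)\subset(-1,2)\times(-1,1)^{d-1}$. Each of the lines $\ker\pi$ and $v+\ker\pi$ touches $Z$ at one point. It leaves through a base in one direction and through the side in the other. The distance from $Z$ grows linearly in both directions, since the chords pass through the center of a ball of fixed radius in $R$. So the fibers have length $O(\delta)$, and (ii) holds. We have $r=d$, $N\asymp Y$ and $|\Xi|\asymp1$.
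\end{proof}

In the next two proofs, $I$ and $J$ are sets of indices of sizes $a$ and $b$, with chosen elements $i_0$ and $j_0$, and
\[
\theta=(\epsilon_1/Y)^{1/a},\qquad\theta'=(\epsilon_1/Y)^{1/b},
\]
where the constant $\epsilon_1$ is chosen last and is small. The parameters $\gamma$ range over
\begin{equation}\label{EQ:GAMMA}
|\gamma_j|\le\theta\ \ (j\in J),\qquad|\gamma_i|\le\theta'\ \ (i\in I),\qquad\gamma_{i_0}=\gamma_{j_0}=0.
\end{equation}

\begin{prop}\label{PROP:L2}
Parallelepipeds and simplices satisfy ($L_{\kb}$).
\end{prop}
\begin{proof}
We may assume $[0,1]^d\subset\overline R\subset[0,\infty)^d$. Let $\{1,\dots,d\}=I\sqcup J$ with $a=\lfloor d/2\rfloor$. Fix a small $\epsilon>0$ and consider the forms
\[
\zeta=y+\sum_I\alpha_iu_i+\sum_J\gamma_ju_j,\qquad\zeta'=y-\sum_J\alpha_ju_j+\sum_I\gamma_iu_i,
\]
where each $\alpha$ lies in a small fixed neighborhood of $\epsilon$. Let $v_0$ have $y=1$, $u_i=1/2$ on $I$ and $u_j=-1/2$ on $J$. Let $\Xi$ consist of the maps $\pi=U\circ(\zeta,\zeta')$, where $U$ is a $2\times2$ matrix in a small fixed neighborhood of
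\[
(\zeta,\zeta')\mapsto\Big(\frac{\zeta}{1+a\epsilon/2},\ \frac{\zeta}{1+a\epsilon/2}-\frac{\zeta'}{1+b\epsilon/2}\Big).
\]
In the span of the two components of $\pi$, the form $\zeta$ is the only one with $y$-coefficient $1$ and $u_{j_0}$-coefficient $0$. The same holds for $\zeta'$ with $u_{i_0}$. So $(U,\alpha,\gamma)$ are smooth coordinates for $\pi$, and $|\Xi|\asymp\theta^{b-1}\theta'^{\,a-1}$.

Since $\pi(v_0)$ is close to $e_1$, we can take $W$ to be a ball of small fixed radius in $\pi^{-1}(e_1)$ near $v_0$. For $v\in W$ let $\lambda=1$, and put $x_i=0$ on $I$ and $x_j=-u_j$ on $J$. Then $x'_j=0$ on $J$. Condition (i) holds because $\pi(u,y)=(y,0)+O(\epsilon)$ on $Z^\delta$.

On $Z^\delta$, the coordinates $y$ and $u_i$ with $i\in I$ are at least $-\delta$. So the equation $\zeta=0$ forces all of them to be $O(\theta)$. Since $\ker\pi$ is a graph of bounded slope over the coordinates other than $y$ and $u_{j_0}$, the fiber over $0$ has volume $O(\theta^a)$. In the same way, $\zeta'$ shows that the fiber over $e_1$ has volume $O(\theta'^{\,b})$. This gives (ii). Finally, $N\asymp Y$ and $Y^{-2}|\Xi|\asymp Y^{-d(d-1)/(ab)}=Y^{-\kb}$.
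\end{proof}

\begin{prop}\label{PROP:L3}
A simplex satisfies ($L_\kappa$) with $\kappa=3+1/\lfloor d/2\rfloor$, and it satisfies ($\wt L_{\wt\kappa}$).
\end{prop}
\begin{proof}
Use barycentric coordinates. Let $\{0,\dots,d\}=I\sqcup J$ with $a=\lfloor d/2\rfloor+1$ and $b=\lceil d/2\rceil$, and put $s=\sum_Iu_i=-\sum_Ju_j$. Take $r=1$, and let $\Xi$ consist of the forms
\[
\xi=\alpha s+\alpha'y+\sum_{i=0}^d\gamma_iu_i,
\]
with $\alpha,\alpha'$ close to $1/2$ and $\gamma$ as in (\ref{EQ:GAMMA}). Then $Y^{-1}|\Xi|\asymp Y^{-\beta}$, with $\beta=\wt\kappa$ as in (\ref{EQ:BETA}). Let
\[
W=\{\xi=1,\ \ u_i\ge0\ (i\in I),\ \ u_j\le0\ (j\in J),\ \ 1-\theta\le s\le1\}.
\]
It has volume $\asymp\theta$. For $v\in W$ let $\lambda=1$, and put $x_j=-u_j$ on $J$, $x_{i_0}=1-s$, and $x_i=0$ otherwise. Then $x_i\le\theta$ on $I$, and $x_j'=0$ on $J$.

On $Z^\delta$, the coordinates $y$ and $u_i$ with $i\in I$ are at least $-C\theta$. Up to $O(\theta)$, the form $\xi$ is a combination of them with coefficients close to $1/2$. So $\xi\ge-C\theta$ on $Z^\delta$, and the fiber over $0$ has volume $O(\theta^a)$. Arguing from $v$ with the coordinates in $J$, we find that $\xi\le1+C\theta'$ on $Z^\delta$, and that the fiber over $1$ has volume $O(\theta'^{\,b})$. Thus (i) and (ii) hold with $N\asymp Y^{1-1/a}$. We obtain ($L_\kappa$) with
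\[
\kappa=\frac{\beta a}{a-1}=3+\frac{(b-a+1)^2+a-1}{(a-1)b}=3+\frac1{\lfloor d/2\rfloor}.
\]

For the second statement, replace the last condition in $W$ by $1\le s\le5/4$, and take $\lambda=s$ and $x_{i_0}=0$. The same estimates hold, and now $N\asymp Y$.
\end{proof}

\subsection{Proof of Theorems \ref{THM:CONVEX}--\ref{THM:TAIL}}
Apply Proposition~\ref{PROP:TRANSFER}. Theorem~\ref{THM:CONVEX} follows from Propositions~\ref{PROP:CONVEX} and~\ref{PROP:L1}. Theorem~\ref{THM:BOX} follows from Propositions~\ref{PROP:BOX} and~\ref{PROP:L2}. In Theorem~\ref{THM:OSC}, part (a) follows from Propositions~\ref{PROP:LONG} and~\ref{PROP:L3}, and part (b) from Propositions~\ref{PROP:L2} and~\ref{PROP:L3}. The upper bound in part (c) comes from Proposition~\ref{PROP:CONVEX} if $d=2$, and from Proposition~\ref{PROP:UNIT} if $d\ge11$. The same propositions give Theorem~\ref{THM:TAIL}. \qed

\appendix
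\section{Volumes of Caps}

The following is an integrated form of a count of caps due to Arya, Arya, da Fonseca and Mount \cite{AAFM}. The idea of pairing Macbeath regions with their polars is taken from that work.

\begin{lem}\label{LEM:CAPS}
For a convex body $K\subset\RR^n$ and $h>0$, we have $\int_{|e|=1}|C_K(e,h)|^2\,de\ll_K h^{n+1}$.
\end{lem}
\begin{proof}
By John's theorem, the cap $C_K(e,h)$ contains an ellipsoid of comparable volume. Let $O_e$ be the concentric ellipsoid of half the size. For $z\in K$ put $K_z=(K-z)\cap(z-K)$. If $z\in O_e$, then $|K_z|\gg|C_K(e,h)|$, the point $z$ is within $h$ of $\partial K$, and $e\in hK_z^\circ$. For fixed $z$, the unit vectors in $hK_z^\circ$ have measure $\ll h^n|K_z^\circ|\ll h^n/|K_z|$. By Fubini's theorem,
\[
\int|C_K(e,h)|^2\,de\ll\int\!\!\int_{O_e}|K_z|\,dz\,de\ll h^n\,\big|\{z\in K:\operatorname{dist}(z,\partial K)\le h\}\big|\ll h^{n+1}.\qedhere
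\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAFM} R. Arya, S. Arya, G. D. da Fonseca and D. M. Mount, \emph{Optimal bound on the combinatorial complexity of approximating polytopes}, arXiv:1910.14459.

\bibitem{BT} M. V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. A 356 (1977), 375--394.

\bibitem{BK} V. Berth\'e and D. H. Kim, \emph{Some constructions for the higher-dimensional three-distance theorem}, arXiv:1806.02721.

\bibitem{BG} M. Bj\"orklund and A. Gorodnik, \emph{Central limit theorems for Diophantine approximants}, arXiv:1804.06084.

\bibitem{BHJRS} P. M. Bleher, Y. Homma, L. L. Ji, R. K. W. Roeder and J. D. Shen, \emph{Nearest neighbor distances on a circle: multidimensional case}, J. Stat. Phys. 146 (2012), 446--465.

\bibitem{GS} J. F. Geelen and R. J. Simpson, \emph{A two dimensional Steinhaus theorem}, Australas. J. Combin. 8 (1993), 169--197.

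\bibitem{G} P. M. Gruber, \emph{Convex and Discrete Geometry}, Springer, 2007.

\bibitem{HKSW} A. Haynes, H. Koivusalo, L. Sadun and J. Walton, \emph{Gaps problems and frequencies of patches in cut and project sets}, arXiv:1411.0578.

\bibitem{HM} A. Haynes and J. Marklof, \emph{Higher dimensional Steinhaus and Slater problems via homogeneous dynamics}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 537--557.

\bibitem{HR} A. Haynes and R. Roeder, \emph{Level spacing statistics for the multi-dimensional quantum harmonic oscillator: algebraic case}, arXiv:2006.06157.

\bibitem{KL} R. Kannan and L. Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. 128 (1988), 577--602.

\bibitem{K1} S. Kim, \emph{Mean value formulas on sublattices and flags of the random lattice}, arXiv:2005.10874.

\bibitem{K2} S. Kim, \emph{Bounds on the gaps in the fractional parts of a linear form}, arXiv:2312.02414.

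\bibitem{M} J. Marklof, \emph{The $n$-point correlations between values of a linear form}, Ergodic Theory Dynam. Systems 20 (2000), 1127--1172.

\bibitem{MS} J. Marklof and A. Str\"ombergsson, \emph{The three gap theorem and the space of lattices}, Amer. Math. Monthly 124 (2017), 741--745.

\bibitem{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.

\bibitem{S} A. Str\"ombergsson, \emph{On the probability of a random lattice avoiding a large convex set}, arXiv:1008.3805.

\bibitem{W} A. Weil, \emph{Sur quelques r\'esultats de Siegel}, Summa Brasil. Math. 1 (1946), 21--39.

\end{thebibliography}

\end{document}
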